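\documentclass[leqno,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mf}{\mathfrak{M}}

\title{Lower bounds for the number of scattering resonances of Schr\"odinger operators with a rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

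\maketitle

\begin{abstract}
Let $V\neq0$ be a real, bounded, compactly supported function on $\R^d$, with $d\geq3$ odd, and let $n_V(r)$ count the resonances of $-\Delta+V$ in the disc of radius $r$. We prove that one continuous symmetry forces many resonances. If $V$ is invariant under a one-parameter group of rotations, then for every $\epsilon>0$ and all large $r$
$$n_V(r)\geq r^{d-4-\epsilon}.$$
If $V$ is a potential of revolution, then $n_V(r)\geq cr^{d-1}$. No hypothesis of sign, regularity or genericity is made. We also disprove a conjecture of Dinh and Vu: the exceptional set in their theorem on holomorphic families of potentials need not be a countable union of analytic sets.
\end{abstract}

\noindent
{\bf Classification AMS 2020}: 35P25, 47A40, 81U24.

\section{Introduction} \label{intro}

Let $d\geq3$ be odd and let $V$ be a bounded function on $\R^d$ which vanishes outside the ball $\overline\B_a$. The resolvent $R_V(\lambda):=(-\Delta+V-\lambda^2)^{-1}$, cut off on both sides, continues meromorphically from the upper half-plane to $\C$. Its poles are the {\it resonances}. Write $n_V(r)$ for the number of those of modulus at most $r$, with multiplicities, and $N_V(r):=\int_0^r(n_V(t)-n_V(0))t^{-1}dt$. This paper is about lower bounds for $n_V(r)$ which hold for each potential of a given class, with no exception. The book \cite{DZ} and the survey \cite{Z4} give the background.

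From above, Zworski \cite{Z2} proved that $n_V(r)=O(r^d)$. Stefanov \cite{St} found the best constant $c_d$ such that
\begin{equation} \label{e:upper}
N_V(r)\leq \frac{c_da^d}{d}\,r^d+o(r^d) \quad\mbox{as}\quad r\to\infty.
\end{equation}
The asymptotic $n_V(r)\sim c_da^dr^d$ holds for real radial potentials of class $C^2$ on $\overline\B_a$ with a jump at the boundary \cite{Z1,St,DV}. From these examples, pluripotential theory gives maximal growth for generic potentials, see \cite{C2,CH,C4,DV,DN,Cu}. That method gives no information on any given potential.

Zworski \cite{Z4} conjectured that $n_V(r)\geq cr^d$ for every real $V\neq0$. The published bounds for individual non-radial potentials are much weaker. If $V$ has a fixed sign and stays away from $0$ on a ball, there are at least $cr^{d-1}$ purely imaginary resonances of modulus at most $r$, by Lax--Phillips \cite{LP} and Vasy \cite{Va}. If $V$ is smooth and may change sign, S\'a Barreto \cite{SB} proved that $\limsup n_V(r)/r>0$, after \cite{SBZ,C1}. For real $V\neq0$ which is only bounded, Smith and Zworski \cite{SZ} obtained one resonance, and infinitely many if $V\in H^{(d-3)/2}$.

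Our first main result says that any continuous symmetry brings the exponent within $4$ of the largest possible one, whatever the dimension.

\begin{theorem} \label{t:main_1}
Let $d\geq5$ be odd. Let $V\neq0$ be a real, bounded, compactly supported potential which is invariant under a non-trivial one-parameter subgroup of ${\rm SO}(d)$. Put $\kappa:=d-2$ if $\int V\neq0$ and $\kappa:=d-4$ otherwise. Then $\limsup_{r\to\infty}r^{-\kappa}n_V(r)>0$, and for every $\epsilon>0$
$$n_V(r)\geq r^{\kappa-\epsilon}\quad\mbox{for all $r$ large enough}.$$
\end{theorem}

The proof is in Section \ref{s:circle}. A different mechanism gives better exponents in low dimension or for larger groups. Write
$$\R^d=\R^{d_1}\times\cdots\times\R^{d_q}\times\R^e \quad\mbox{with}\quad q\geq1,\ d_i\geq2,\ e\geq0,$$
and denote the points by $(x_1,\ldots,x_q,y)$. Our second main result is proved in Section \ref{s:multi}.

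\begin{theorem} \label{t:main_2}
Let $d\geq3$ be odd. Let $V\neq0$ be a real, bounded, compactly supported potential of the form $V=v(|x_1|,\ldots,|x_q|,y)$, and let $p:=q+e$ be the number of variables of $v$. Then there is $c>0$ such that
$$n_V(r)\geq c\,r^{d+1-p}\quad\mbox{for all $r$ large enough}.$$
\end{theorem}

For $p=2$ we get $n_V(r)\geq cr^{d-1}$. This covers all potentials of revolution, for instance non-zero finite sums of radial potentials with collinear centers and arbitrary signs. In $\R^3$ it covers every potential with a continuous symmetry. For $p=1$ we get $n_V(r)\geq cr^d$, with no condition at the boundary of the support. The two theorems together show that, in every odd dimension $d\geq3$, a real bounded potential $V\neq0$ with compact support and a continuous symmetry has infinitely many resonances.

As far as we know, no superlinear lower bound valid for all smooth potentials of revolution was available before. We do not prove Zworski's conjecture for any non-radial potential, and we do not know whether our exponents are optimal. The reality of $V$ cannot be dropped: for $d\geq5$, some of Christiansen's complex potentials without resonances \cite{C3} are invariant under ${\rm SO}(d-2)$.

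Here is the idea. Deriving resonances from the heat trace, through the Birman--Krein formula and the Hadamard factorization of the scattering determinant, is classical \cite{SBZ,C1,Z3,SZ}. In odd dimension it yields little, because the leading heat coefficients are absorbed by the exponential factor in the factorization. A symmetry splits the determinant into partial determinants. A partial determinant with angular momentum $l$ equals $1$ to order $2l$ at the origin. So it has no exponential factor, and its zeros satisfy about $l$ exact sum rules. Its heat trace at time $l^{-2}$ must then be produced by zeros. Circle actions were used in \cite{C3,Au} for the opposite purpose, namely to build complex potentials which create no resonance.

Our last result concerns the exceptional set in the generic theory. For $0<\delta\leq1$, let $\Mf_a^\delta$ be the set of $V\in L^\infty(\B_a,\C)$ such that $n_V(r)=c_da^dr^d+O(r^{d-\delta+\epsilon})$ for all $\epsilon>0$. Dinh and Vu \cite[Th.~1.1]{DV} proved that $\ind_{\B_a}\in\Mf_a^{3/4}$. They also proved the following \cite[Th.~1.2]{DV}: if a uniformly bounded holomorphic family $V_\vartheta$ in $L^\infty(\B_a,\C)$, over a connected open subset of $\C^n$, meets $\Mf_a^\delta$, then $V_\vartheta\in\Mf_a^{\delta/4}$ outside a pluripolar set $E$. They conjectured that $E$ is always a countable union of analytic sets. This fails for a pencil of real radial potentials.

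\begin{theorem} \label{t:main_3}
There is a real radial $U\in L^\infty(\B_1)$ such that the potentials $V_\vartheta:=\vartheta\ind_{\B_1}-U$, $|\vartheta|<2$, have the following properties.
\begin{enumerate}
\item[{\rm (a)}] $V_\vartheta\in\Mf_1^{3/16}$ for $\vartheta$ outside a polar set.
\item[{\rm (b)}] For $\vartheta$ in a dense $G_\delta$ subset of a real interval, $V_\vartheta$ belongs to none of the classes $\Mf_1^\delta$, $0<\delta\leq1$.
\end{enumerate}
\end{theorem}

The set in (b) is uncountable, while proper analytic subsets of a disc are countable. The short proof is in Section \ref{s:holo}. It concerns the remainder in the asymptotic formula, not the leading term.

\medskip
\noindent
{\bf Notation and convention.} The symbols $\B_a$, $\D(r)$, $\Sb^{d-1}$ and $\C_+$ stand for the ball of radius $a$ in $\R^d$, the disc of radius $r$ in $\C$, the unit sphere and the upper half-plane. The space of spherical harmonics of degree $j$ is $H_j$. The trace norm is $\|\cdot\|_1$ and $\Eb$ is an expectation. Zeros are repeated according to multiplicity. In Sections \ref{s:det} to \ref{s:multi} the potential $V$ is real and fixed, and $P_g:=-\Delta+gV$ for $0\leq g\leq1$. Constants, including those hidden in $\lesssim$ and $\gtrsim$, may depend on $V$ but not on the channel (see Section \ref{s:det}).

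\section{Some properties of partial scattering determinants} \label{s:det}

Let $\chi:=\ind_{\B_a}$ and consider $K(\lambda):=\chi R_0(\lambda)\chi$ on $L^2(\B_a)$. We recall some standard facts, see \cite[Ch.~3]{DZ} and \cite{Fr}. The family $K(\lambda)$ is entire, consists of compact operators and satisfies
\begin{equation} \label{e:K}
\|K(\lambda)\|\lesssim(1+|\lambda|)^{-1}\quad\mbox{for}\quad\Im\lambda\geq-1.
\end{equation}
If $\E(\lambda):L^2(\Sb^{d-1})\to L^2(\B_a)$ is the operator with kernel $e^{i\lambda x\cdot\omega}$, then
\begin{equation} \label{e:T}
T(\lambda):=K(\lambda)-K(-\lambda)=\frac{i\lambda^{d-2}}{2(2\pi)^{d-1}}\,\E(\lambda)\E(\overline\lambda)^*.
\end{equation}
The non-zero resonances are the points where $I+VK(\lambda)$ is not invertible, and the multiplicities agree. Only finitely many of them lie in $\overline\C_+$. The scattering determinant is
\begin{eqnarray} \label{e:s}
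s_V(\lambda)&=&\det\big[(I+VK(\lambda))^{-1}(I+VK(-\lambda))\big]\\
&=&\det\big[I-(I+VK(\lambda))^{-1}VT(\lambda)\big].\nonumber
\end{eqnarray}
If $z\in\C_+$ is not a resonance, the order of vanishing of $s_V$ at $z$ is the multiplicity of $-z$ as a resonance.

We call {\it channel of height $l$} a subspace
$$\Hc=L^2(\R_+,\rho^{d-1}d\rho)\otimes\Kc\subset L^2(\R^d)$$
such that $V\Hc\subset\Hc$ and $\Kc$ is the closed span of some spherical harmonics of degrees at least $l$. The orthogonal projection $\Pi$ onto $\Hc$ commutes with $\Delta$, $V$, $\chi$ and $K(\lambda)$. The {\it partial determinant} $s(\lambda)$ of the channel is defined by (\ref{e:s}) with all operators restricted to $\Hc\cap L^2(\B_a)$. It is meromorphic on $\C$ and $s(\lambda)s(-\lambda)=1$. Its zeros are denoted by $z_j$.

\begin{lemma} \label{l:basic}
There are $l_0>d$ and $c_0>0$ such that every channel of height $l\geq l_0$ has the following properties.
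\begin{enumerate}
\item[{\rm (a)}] $\|V\|_\infty\|K(\lambda)\Pi\|\leq1/2$ for $\Im\lambda\geq-1$. In particular, $s$ is holomorphic there.
\item[{\rm (b)}] $\Im z_j>1$ and $|z_j|\geq c_0l$ for all $j$, and $s(\lambda)=1+O(\lambda^{2l+1})$ as $\lambda\to0$.
\item[{\rm (c)}] $\log|s(\lambda)|\lesssim(1+|\lambda|)^d$ for $\Im\lambda\geq0$.
\end{enumerate}
Moreover, the partial determinants of finitely many pairwise orthogonal channels of heights at least $l_0$ have altogether at most $n_V(r)$ zeros in $\overline\D(r)$.
\end{lemma}
\proof
Let $\Pi_L$ be the projection onto the harmonics of degrees $\geq L$. It tends to $0$ strongly. Since $K(\lambda)$ is compact and continuous in $\lambda$, we have $\|K(\lambda)\Pi_L\|\to0$ locally uniformly. With (\ref{e:K}), this gives (a). It follows that $s$ has neither zeros nor poles in $|\Im\lambda|\leq1$. The relation $s(\lambda)s(-\lambda)=1$ then shows that $\Im z_j>1$.

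The Taylor polynomial of $e^{i\lambda x\cdot\omega}$ of degree $L-1$ is orthogonal, as a function of $\omega$, to the harmonics of degrees $\geq L$. So the Hilbert--Schmidt norm of $\E(\lambda)\Pi_L$ is $\lesssim\sum_{j\geq L}(a|\lambda|)^j/j!$. With $c_0:=1/(2ea)$, we get from (\ref{e:T})
\begin{equation} \label{e:T_small}
\|T(\lambda)\Pi_L\|_1\lesssim|\lambda|^{d-2}\Big(\frac{ea|\lambda|}{L}\Big)^{2L}\lesssim L^{d-2}4^{-L}\quad\mbox{for}\quad|\lambda|\leq c_0L.
\end{equation}
Taking $L=l$ in the second formula of (\ref{e:s}) gives the rest of (b), if $l_0$ is large.

For (c), take $L:=\lceil|\lambda|/c_0\rceil+1$. The operator $T(\lambda)(I-\Pi_L)$ has rank $O(L^{d-1})$ and norm $e^{O(L)}$, and $T(\lambda)\Pi_L$ has bounded trace norm. Weyl's inequality $|\det(I-B)|\leq\prod(1+\mu_j(B))$, where the $\mu_j$ are the singular values, yields (c).

Finally, $s_V$ is the product of the given partial determinants and of the determinant on the orthogonal complement of the channels. This last factor is holomorphic at each point of $\C_+$ which is not a resonance. Choose $l_0$ so that $\D(c_0l_0)$ contains all the resonances lying in $\C_+$. Then none of them is a zero of one of the given partial determinants, and the last assertion follows.
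\endproof

We now relate $s$ to the {\it heat trace} of the channel
$$h(t):=\tr\,\Pi\big(e^{-tP_1}-e^{-tP_0}\big).$$
The Gaussian bound on the heat kernel shows that $Ve^{-tP_g}$ is of trace class. Duhamel's formula then shows that the same holds for $e^{-tP_1}-e^{-tP_0}$, and that
\begin{equation} \label{e:Duhamel}
\tr\,B\big(e^{-tP_1}-e^{-tP_0}\big)=-t\int_0^1\tr\big(BVe^{-tP_g}\big)\,dg
\end{equation}
for every bounded operator $B$ which commutes with $\Delta$ and $V$.

Assume from now on that the height is at least $l_0$. On $\Hc\cap L^2(\B_a)$, the cut-off resolvent of $P_g$ is $K_g(\lambda):=K(\lambda)(I+gVK(\lambda))^{-1}$. By Lemma \ref{l:basic}(a), it is holomorphic and bounded for $\Im\lambda\geq-1$. For $\lambda\geq0$ define
\begin{eqnarray*}
\Gamma_g(\lambda^2)&:=&\frac{1}{2\pi i}\big(K_g(\lambda)-K_g(-\lambda)\big)\\
&=&\frac{1}{2\pi i}(I+gK(\lambda)V)^{-1}T(\lambda)(I+gVK(-\lambda))^{-1}.
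\end{eqnarray*}
These operators are non-negative and $\|\Gamma_g(\lambda^2)\|_1\lesssim\lambda^{d-2}$. By Stone's formula,
\begin{equation} \label{e:Stone}
\chi e^{-tP_g}\chi=\int_0^\infty e^{-tE}\,\Gamma_g(E)\,dE\quad\mbox{on}\quad\Hc\cap L^2(\B_a).
\end{equation}
The {\it spectral shift function} of the channel is
$$\xi(E):=\int_0^1\tr\big(V\Gamma_g(E)\big)\,dg.$$
It is real, continuous and polynomially bounded, and $\xi(0)=0$. The next lemma is a case of the formulas of Birman--Krein and Birman--Solomyak \cite{BS}. We include its proof.

\begin{lemma} \label{l:BK}
For $\lambda\geq0$ and $t>0$ we have
$$s(\lambda)=e^{-2\pi i\xi(\lambda^2)}\quad\mbox{and}\quad h(t)=-t\int_0^\infty e^{-tE}\xi(E)\,dE.$$
\end{lemma}
\proof
The second identity follows from (\ref{e:Duhamel}) and (\ref{e:Stone}). For the first one, put $A_\pm:=I+gVK(\pm\lambda)$ and $s_g:=\det(A_+^{-1}A_-)$, all operators being restricted to the channel. Then $s_0=1$, $s_1=s(\lambda)$ and
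$$\frac{\partial_gs_g}{s_g}=\tr\big[(\partial_gA_-)A_-^{-1}-(\partial_gA_+)A_+^{-1}\big]=-2\pi i\,\tr\big(V\Gamma_g(\lambda^2)\big).$$
It remains to integrate in $g$.
\endproof

The following proposition contains the sum rules mentioned in the Introduction.

\begin{proposition} \label{p:sum}
For a channel of height $l\geq l_0$ and every even integer $k$ with $d<k\leq2l$, we have
$$\frac{s'(\lambda)}{s(\lambda)}=\sum_j\Big(\frac{\lambda}{z_j}\Big)^k\frac{2z_j}{\lambda^2-z_j^2}\cdot$$
\end{proposition}
\proof
By Lemma \ref{l:basic}, there are $O(r^d)$ zeros in $\D(r)$. Let $F$ be their Weierstrass product of genus $d$. Then $s(\lambda)=e^{G(\lambda)}F(\lambda)/F(-\lambda)$ with $G$ entire. As in \cite{Z3}, we first check that $G$ is a polynomial of degree at most $d$.

Since $|s|=1$ on $\R$ and $s(\lambda)s(-\lambda)=1$, the zeros are symmetric under $z\mapsto-\overline z$. Hence $|F(\lambda)|=|F(-\lambda)|$ on $\R$ and $u:=\Re G$ vanishes on $\R$. So we can write $u(re^{i\theta})=\sum_{n\geq1}b_nr^n\sin n\theta$. The function $F$ has order at most $d$. By the minimum modulus theorem for canonical products and Lemma \ref{l:basic}(c), there are arbitrarily large $r$ such that $u(re^{i\theta})\leq\Lambda:=r^{d+1/2}$ for $0\leq\theta\leq\pi$. Using $|\sin n\theta|\leq n\sin\theta$, we obtain for these $r$
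$$\frac\pi2|b_n|r^n\leq2\Lambda+n\int_0^\pi(\Lambda-u)\sin\theta\,d\theta=(2n+2)\Lambda-\frac{n\pi}{2}b_1r.$$
Thus $b_n=0$ for $n>d$, as claimed.

As $d$ is odd, logarithmic differentiation gives
$$\frac{s'(\lambda)}{s(\lambda)}=G'(\lambda)+\sum_j\Big(\frac{\lambda}{z_j}\Big)^{d+1}\frac{2z_j}{\lambda^2-z_j^2}\cdot$$
The left-hand side is $O(\lambda^{2l})$ at $0$. Comparing Taylor coefficients, we find that $G'=0$ and that
$$\sum_jz_j^{-k-1}=0\quad\mbox{for $k$ even},\ d<k<2l.$$
The terms of the series in the statement for $k$ and for $k+2$ differ by $2\lambda^kz_j^{-k-1}$. The proposition follows by induction on $k$.
\endproof

\section{Lower bounds for the number of zeros in a channel} \label{s:zeros}

We give two consequences of Proposition \ref{p:sum}. The first one is useful when the heat trace of the channel is large.

\begin{proposition} \label{p:large}
For every even $k>d$ there is $C_k>0$ such that, for all channels of height $l\geq\max(l_0,k)$ and all $t>0$,
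$$|h(t)|\leq C_k\sum_j\big(\sqrt t\,|z_j|\big)^{-k}.$$
\end{proposition}
\proof
For real $\lambda$ we have $|\lambda^2-z_j^2|\geq|z_j|\Im z_j\geq|z_j|$. So the series of Proposition \ref{p:sum} is dominated by $2|\lambda|^k\sum|z_j|^{-k}$. We integrate by parts in Lemma \ref{l:BK}, use that $s'/s$ is even, and integrate term by term. With $w_j:=\sqrt t\,z_j$, this gives
$$h(t)=\frac{1}{4\pi i}\int_\R e^{-t\lambda^2}\frac{s'(\lambda)}{s(\lambda)}\,d\lambda=\sum_j\frac{w_j^{-k}}{2\pi i}\int_\R\frac{x^ke^{-x^2}}{x-w_j}\,dx.$$
Since $\Im w_j>0$, the last integral can be moved to the line $\Im x=-1$. There it is bounded by a constant depending only on $k$.
\endproof

The second consequence applies even when the heat trace is small. It says that a channel either has many zeros or is almost free. The argument is in the spirit of Tur\'an's power sum method.

\begin{proposition} \label{p:small}
Let $A\geq1$ and let $l$ be large enough, depending on $A$. If the partial determinant of a channel of height $l$ has at most $l/10$ zeros in $\overline\D(8Al)$, then
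$$|\xi(E)|\leq2^{-l}\quad\mbox{for}\quad0\leq E\leq A^2l^2.$$
\end{proposition}
\proof
Put $w_j:=z_j/(Al)$ and let $f$ be the logarithmic derivative of $x\mapsto s(Alx)$. By Proposition \ref{p:sum},
$$f(x)=\sum_j\Big(\frac{x}{w_j}\Big)^{d+1}\frac{2w_j}{x^2-w_j^2}\cdot$$
Let $w_1,\ldots,w_n$ be the $w_j$ of modulus at most $8$, so that $n\leq l/10$. Define
$$Q(x):=\prod_{j\leq n}(x^2-w_j^2).$$
The function $fQ$ is holomorphic in $\D(8)$ and vanishes to order at least $2l$ at $0$.

On the circle $|x|=4$, each factor of $Q$ has modulus at most $80$. The terms of $f$ with $j>n$ contribute $\lesssim\sum_{j>n}|w_j|^{-d-2}\lesssim(Al)^d$, because $n_V(r)=O(r^d)$. For $j\leq n$, the denominator cancels with a factor of $Q$, and $|w_j|\geq c_0/A$. Therefore $|fQ|\leq C_Al^d80^n$ on this circle. Schwarz's lemma gives
$$|fQ|\leq C_Al^d\,80^n4^{-l}\quad\mbox{on}\quad\overline\D(2).$$

By Chebyshev's theorem, the monic polynomial $\prod_{j\leq n}(y-|w_j|^2)$ has modulus at least $(3/4)^n$ at some point $y=R^2$ of $[1,4]$. Hence $|Q|\geq(3/4)^n$ on the circle $|x|=R$. Since $(320/3)^{1/10}<1.6$, we obtain for $l$ large
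\begin{equation} \label{e:f_small}
|f|\leq C_Al^d(320/3)^{l/10}4^{-l}\leq2^{-l}\quad\mbox{on}\quad|x|=R.
\end{equation}

The residue theorem gives
$$\frac{1}{2\pi i}\int_{|x|=R}xf(x)\,dx=2\sum_{|w_j|<R}w_j.$$
The left-hand side has modulus at most $4\cdot2^{-l}$, while every $w_j$ has imaginary part at least $1/(Al)$. So for $l$ large the sum is empty. Then $f$ is holomorphic in $\overline\D(R)$, and (\ref{e:f_small}) holds on $\overline\D(1)$ by the maximum principle. By Lemma \ref{l:BK}, we have $-2\pi i\,\xi(A^2l^2x^2)=\int_0^xf$ for $0\leq x\leq1$. This completes the proof.
\endproof

\section{Schr\"odinger operators with a circle symmetry} \label{s:circle}

This section contains the proof of Theorem \ref{t:main_1}. The closure of the given one-parameter group is a non-trivial torus which preserves $V$. It contains a circle. So $V$ is invariant under the rotations $\gamma_\theta:=e^{\theta X}$, where $X\neq0$ is skew-symmetric and $\gamma_{2\pi}=I$. Let $w:=\|X\|$ and $U_\theta f:=f\circ\gamma_\theta$. For $m\in\Z$ define
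$$\Hc_m:=\big\{f\in L^2(\R^d):\ U_\theta f=e^{im\theta}f\mbox{ for all }\theta\big\}.$$
The weights of the circle on polynomials of degree $j$ have modulus at most $wj$. So $\Hc_m$ is a channel of height $\lceil|m|/w\rceil$. Let $h_m$ be its heat trace. We have the absolutely convergent expansion
$$H(t,\theta):=\tr\,U_\theta\big(e^{-tP_1}-e^{-tP_0}\big)=\sum_{m\in\Z}e^{im\theta}h_m(t).$$
For $u\in\R$ define
\begin{eqnarray*}
F_1(u)&:=&\int V(x)\,e^{-u^2|Xx|^2/4}\,dx,\\
F_2(u)&:=&\int\Big(\frac{V(x)^2}{2}-\frac{u^4|X^2x|^2}{48}V(x)\Big)e^{-u^2|Xx|^2/4}\,dx.
\end{eqnarray*}

\begin{lemma} \label{l:equivariant}
For $0<t\leq1$ and $u\in\R$ we have
$$(4\pi t)^{d/2}H(t,\sqrt t\,u)=-tF_1(u)+t^2F(t,u),$$
where $|F(t,u)|\lesssim1+u^4$ and $F(t,u)\to F_2(u)$ as $t\to0$ for each fixed $u$.
\end{lemma}
\proof
Put $\theta:=\sqrt t\,u$. Let $(b_\alpha)_{0\leq\alpha\leq1}$ be the Brownian bridge from $0$ to $0$ associated with $\Delta$. By the Feynman--Kac formula \cite{Si}, the kernel of $e^{-tP_g}$ at $(\gamma_\theta x,x)$ equals
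$$(4\pi t)^{-d/2}e^{-|\gamma_\theta x-x|^2/4t}\,\Eb\,e^{-gtJ(x)},$$
where
$$J(x):=\int_0^1V\big(x+\alpha(\gamma_\theta x-x)+\sqrt t\,b_\alpha\big)\,d\alpha.$$
Since $|J|\leq\|V\|_\infty$, identity (\ref{e:Duhamel}) gives
$$(4\pi t)^{d/2}H(t,\theta)=-t\int V(x)\,e^{-|\gamma_\theta x-x|^2/4t}\Big(1-\frac t2\,\Eb J(x)+O(t^2)\Big)dx.$$

For fixed $u$, we have $\Eb J\to V$ in $L^2$ as $t\to0$. This is clear when $V$ is continuous with compact support. It extends by density, because the maps $V\mapsto\Eb J$ are uniformly bounded on $L^2$ for small $\theta$. Next, decomposing $X$ into planar blocks shows that
$$0\leq\theta^2|Xx|^2-|\gamma_\theta x-x|^2\leq\frac{\theta^4}{12}|X^2x|^2,$$
and that the second inequality is an equality up to $O(\theta^6)$ on $\B_a$. Inserting these facts in the previous formula proves the lemma.
\endproof

\begin{lemma} \label{l:not_polynomial}
If $F_1\not\equiv0$, then $F_1$ is not a polynomial. The function $F_2$ is never a polynomial.
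\end{lemma}
\proof
The first assertion holds because $F_1$ tends to $0$ at infinity. For the second one, note that $|X^2x|\leq w|Xx|$ and that $X$ has rank at least $2$. Therefore
$$\int_{\B_a}|X^2x|^2e^{-u^2|Xx|^2/4}\,dx\lesssim u^{-4}\quad\mbox{for}\quad|u|\geq1,$$
and $F_2$ is bounded. It is not constant, since $F_2''(0)=-\frac14\int V^2|Xx|^2\,dx<0$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_1}.}
Let $\psi\in C_c^\infty(\R\setminus\{0\})$ and write $\psi(y)=\int\widehat\psi(u)e^{iuy}du$. By Lemma \ref{l:equivariant} and dominated convergence, as $t\to0$,
\begin{eqnarray*}
\sum_m\psi(\sqrt t\,m)h_m(t)&=&\int\widehat\psi(u)H(t,\sqrt t\,u)\,du\\
&=&(4\pi t)^{-d/2}\Big(-t\int\widehat\psi F_1+t^2\int\widehat\psi F_2+o(t^2)\Big).
\end{eqnarray*}
A bounded function which annihilates all such $\widehat\psi$ has its Fourier transform supported at $0$, so it is a polynomial. By Lemma \ref{l:not_polynomial}, we can choose $\psi$ with $\int\widehat\psi F_1\neq0$ if $F_1\not\equiv0$, and with $\int\widehat\psi F_2\neq0$ otherwise. Note that $F_1(0)=\int V$. Writing $t=M^{-2}$, we obtain constants $0<c_1<c_2$ such that for all large $M$
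$$M^\kappa\lesssim\sum_{c_1M\leq|m|\leq c_2M}|h_m(M^{-2})|.$$

The channels in this sum are pairwise orthogonal and have heights $\gtrsim M$. By Lemma \ref{l:basic}, their zeros $z$ satisfy $|z|\geq c_3M$ for some $c_3>0$, and at most $n_V(r)$ of them lie in $\overline\D(r)$. Fix an even integer $k>d$. Proposition \ref{p:large} gives, for $M$ large and with constants depending on $k$,
\begin{equation} \label{e:moment}
M^\kappa\lesssim\sum_z\Big(\frac{M}{|z|}\Big)^k\leq kM^k\int_{c_3M}^\infty\frac{n_V(r)}{r^{k+1}}\,dr.
\end{equation}
If $n_V(r)=o(r^\kappa)$, the right-hand side is $o(M^\kappa)$, which is impossible. This proves the first assertion.

Now let $\eta>0$ and take $k>d(1+\eta)/\eta$. We split the integral in (\ref{e:moment}) at $R:=M^{1+\eta}$ and use $n_V(r)=O(r^d)$ beyond $R$. We get
$$M^\kappa\lesssim n_V(R)+M^kR^{d-k}=n_V(R)+o(1).$$
Since $\kappa\geq1$, it follows that $n_V(R)\gtrsim R^{\kappa/(1+\eta)}$ for all large $R$. As $\eta$ is arbitrary, the theorem is proved.
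\hfill $\square$

\section{Schr\"odinger operators with multi-radial potentials} \label{s:multi}

We turn to Theorem \ref{t:main_2}. Put $\rho_i:=|x_i|$, $\rho:=(\rho_1,\ldots,\rho_q)$ and $\zeta:=(\rho,y)$. So $\zeta$ belongs to $\Omega:=(0,\infty)^q\times\R^e\subset\R^p$. We extend $v$ by $0$ outside $\Omega$.

Let ${\bf j}=(j_1,\ldots,j_q)$ be positive integers and let $Y_i$ be a spherical harmonic of degree $j_i$ on $\Sb^{d_i-1}$. Consider the space $\Hc$ of square integrable functions of the form
$$f(\zeta)\,Y_1(x_1/\rho_1)\cdots Y_q(x_q/\rho_q).$$
It is preserved by $V$. The projection onto $\Hc$ is a weighted average of the elements of ${\rm O}(d_1)\times\cdots\times{\rm O}(d_q)$, so it preserves each $H_j$. It annihilates every monomial which has degree less than $j_i$ in $x_i$ for some $i$. Hence $\Hc$ is a channel of height
$$l:=j_1+\cdots+j_q.$$
After multiplication by $\prod\rho_i^{(d_i-1)/2}$, the restriction of $P_g$ to $\Hc$ becomes the Dirichlet realization on $L^2(\Omega,d\zeta)$ of
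$$-\Delta_\zeta+W+gv,\qquad W:=\sum_{i=1}^q\frac{(j_i+d_i/2-1)^2-1/4}{\rho_i^2}\geq0.$$
In particular, $h$ and $\xi$ depend only on ${\bf j}$. For $\tau\in(0,\infty)^q$ define
$$\omega_\tau(\rho):=\exp\Big(-\sum_i\tau_i^2/\rho_i^2\Big)\quad\mbox{and}\quad\overline v(\rho):=\int_{\R^e}v(\rho,y)\,dy,$$
with $\overline v:=v$ if $e=0$.

\begin{lemma} \label{l:heat}
Let $0<t\leq1$ and $\tau:=\sqrt t\,{\bf j}$. In the following statements, $o(1)$ tends to $0$ as $t\to0$, uniformly for $\tau$ in compact subsets of $(0,\infty)^q$.
\begin{enumerate}
\item[{\rm (a)}] We have $\tr(\Pi|V|e^{-tP_g})\lesssim t^{-p/2}$ and
$$(4\pi t)^{p/2}h(t)=-t\Big(\int\overline v\,\omega_\tau\,d\rho+o(1)\Big).$$
\item[{\rm (b)}] If $\overline v=0$, then $\tr(\Pi Ve^{-tP_0})=0$ for all $t>0$. Moreover, $|h(t)|\lesssim t^{2-p/2}$ and
$$(4\pi t)^{p/2}h(t)=\frac{t^2}{2}\Big(\int v^2\omega_\tau\,d\zeta+o(1)\Big).$$
\end{enumerate}
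\end{lemma}
\proof
Let $b$ be the Brownian bridge in $\R^p$, as in Lemma \ref{l:equivariant}. Define
$$J(\zeta):=\int_0^1v(\zeta+\sqrt t\,b_\alpha)\,d\alpha,\qquad\Lambda(\zeta):=\exp\Big(-t\int_0^1W(\zeta+\sqrt t\,b_\alpha)\,d\alpha\Big),$$
with $\Lambda:=0$ if the path leaves $\Omega$. By the Feynman--Kac formula, the heat kernel of $-\Delta_\zeta+W+gv$ on the diagonal is $(4\pi t)^{-p/2}\,\Eb[\Lambda e^{-gtJ}]$. Since $0\leq\Lambda\leq1$, the first bound in (a) follows. From (\ref{e:Duhamel}) we get
$$(4\pi t)^{p/2}h(t)=-t\int v\,\Eb\Lambda\,d\zeta+\frac{t^2}{2}\int v\,\Eb[\Lambda J]\,d\zeta+O(t^3).$$
As $\Lambda$ does not depend on $y$, the first integral equals $\int\overline v\,\Eb\Lambda\,d\rho$. For every $t>0$ it is also equal to $(4\pi t)^{p/2}\tr(\Pi Ve^{-tP_0})$. Finally, if $t\to0$ and $\tau\to\tau^0$, then $\Lambda\to\omega_{\tau^0}$ almost surely at each point of $\Omega$, and $J\to v$ in $L^2(d\zeta\otimes d\mathbb P)$. All the assertions follow by dominated convergence.
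\endproof

In case (b) we need a sign. It is the positivity of Koplienko's second order spectral shift function \cite{Ko}, which we prove in the form we use.

\begin{lemma} \label{l:positive}
Assume that $\overline v=0$ and $l\geq l_0$. Then the function $\eta(E):=-\int_0^E\xi$ is non-negative and $h(t)=t^2\int_0^\infty e^{-tE}\eta(E)\,dE$.
\end{lemma}
\proof
The formula follows from Lemma \ref{l:BK} by integration by parts. Let $\phi(g):=\tr(\Pi Ve^{-tP_g})$. We have $\phi(0)=0$ by Lemma \ref{l:heat}(b). Duhamel's formula and (\ref{e:Stone}) give
\begin{eqnarray*}
\phi'(g)&=&-t\int_0^1\tr\big(\Pi Ve^{-\alpha tP_g}Ve^{-(1-\alpha)tP_g}\big)\,d\alpha\\
&=&-t\int_0^1\!\!\iint e^{-t(\alpha E+(1-\alpha)E')}\tr\big(V\Gamma_g(E)V\Gamma_g(E')\big)\,dE\,dE'\,d\alpha.
\end{eqnarray*}
The last trace is non-negative, because $V\Gamma_g(E)V$ and $\Gamma_g(E')$ are non-negative operators. By (\ref{e:Duhamel}), $t^{-2}h(t)=-t^{-1}\int_0^1(1-g)\phi'(g)\,dg$. So $t^{-2}h(t)$ is the Laplace transform of a positive measure. The injectivity of the Laplace transform implies that $\eta\geq0$.
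\endproof

\begin{proposition} \label{p:not_free}
There are a compact cube $Z\subset(0,\infty)^q$ with non-empty interior and constants $A\geq1$, $c>0$ such that, for $M$ large enough and ${\bf j}/M\in Z$,
$$\sup_{0\leq E\leq A^2l^2}|\xi(E)|\geq cM^{p-4}.$$
\end{proposition}
\proof
Put $t:=M^{-2}$. We first find a cube $Z$ and a function $\varphi$, equal to $\xi$ or to $\eta$, such that for ${\bf j}/M\in Z$ and $M$ large
\begin{equation} \label{e:Laplace}
\Big|\int_0^\infty e^{-tE}\varphi(E)\,dE\Big|\gtrsim M^p\quad\mbox{and}\quad\int_0^\infty e^{-tE/2}|\varphi(E)|\,dE\lesssim M^p.
\end{equation}

\medskip\noindent
{\bf Case 1.} Assume that $\overline v\neq0$ and take $\varphi:=\xi$. In the variables $\rho_i^{-2}$ and $\tau_i^2$, the integral $\int\overline v\,\omega_\tau\,d\rho$ is the Laplace transform of a non-zero integrable function. So it has no zero on some cube $Z$. Lemmas \ref{l:BK} and \ref{l:heat}(a) give the first inequality. For the second one, we have $|\xi(E)|\leq\int_0^1\tr(|V|\Gamma_g(E))\,dg$, and we apply (\ref{e:Stone}) and the first bound of Lemma \ref{l:heat}(a) at time $t/2$.

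\medskip\noindent
{\bf Case 2.} Assume that $\overline v=0$. Take $\varphi:=\eta$ and any cube $Z$. By Lemma \ref{l:positive}, the two integrals in (\ref{e:Laplace}) are $t^{-2}h(t)$ and $4t^{-2}h(t/2)$. Since $\int v^2\omega_\tau\,d\zeta>0$, Lemma \ref{l:heat}(b) gives both inequalities.

\medskip
On $Z$, the quantity $tl^2$ lies between two positive constants. The second inequality in (\ref{e:Laplace}) gives
$$\int_{A^2l^2}^\infty e^{-tE}|\varphi(E)|\,dE\lesssim e^{-A^2tl^2/2}M^p.$$
Fix $A$ so large that this is at most half of the first integral in (\ref{e:Laplace}). Then the supremum of $|\varphi|$ on $[0,A^2l^2]$ is $\gtrsim tM^p=M^{p-2}$. In Case 1 this is more than we need. In Case 2 we conclude using $|\eta(E)|\leq E\sup_{[0,E]}|\xi|$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_2}.}
Let $Z$ and $A$ be as in Proposition \ref{p:not_free}, and let $M$ be large. If ${\bf j}/M\in Z$, then $M\lesssim l\lesssim M$, and so $cM^{p-4}>2^{-l}$. By Proposition \ref{p:small}, each channel with index ${\bf j}$ has more than $l/10$ zeros in $\overline\D(8Al)$. So it has $\gtrsim M$ zeros in $\overline\D(CM)$, for a constant $C$.

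There are $\gtrsim M^q$ such indices. For each of them, let the $Y_i$ run through orthonormal bases. This gives $\gtrsim\prod M^{d_i-2}$ channels. Altogether we obtain $\gtrsim M^{d-p}$ pairwise orthogonal channels, since $q+\sum(d_i-2)=d-p$. The last assertion of Lemma \ref{l:basic} yields
$$n_V(CM)\gtrsim M^{d-p+1}$$
for all large $M$. This is the desired bound.
\hfill $\square$

\section{Exceptional potentials in a holomorphic family} \label{s:holo}

It remains to prove Theorem \ref{t:main_3}. The potential will be constant on each of a sequence of shells accumulating at the unit sphere. For parameters of Liouville type, it is so close to a potential supported in a smaller ball that too few resonances are seen at certain radii.

Let $\mathcal B$ be the set of $V\in L^\infty(\B_1,\C)$ with $\|V\|_\infty\leq4$, endowed with the $L^1$ distance. For $V\in\mathcal B$ with non-zero resonances $\lambda_j$, define
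$$\widetilde N_V(r):=\sum_j\min(1,|\lambda_j|)\log^+\frac{r}{|\lambda_j|}\cdot$$
For fixed $V$, this differs from $N_V(r)$ by $O(\log r)$.

\begin{lemma} \label{l:continuity}
For fixed $r$, the function $V\mapsto\widetilde N_V(r)$ is continuous on $\mathcal B$.
\end{lemma}
\proof
If $V_i\to V$ in $\mathcal B$, the multiplication operators converge strongly. Since $K(\lambda)$ is compact, $V_iK(\lambda)\to VK(\lambda)$ in norm, locally uniformly in $\lambda$. By the Rouch\'e theorem of Gohberg and Sigal \cite[Appendix C]{DZ}, the points where $I+V_iK$ is not invertible converge, with multiplicities, to those of $I+VK$. The summand in $\widetilde N_V(r)$ is a continuous function of $\lambda_j$ with compact support, which vanishes at $0$. The lemma follows.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_3}.}
Fix a dense sequence $(q_n)$ in $(0,1)$. We construct radii $0=a_1<a_2<\cdots$ tending to $1$, and let $W:=q_n$ on the shell $a_n\leq|x|<a_{n+1}$. For $\vartheta,\tau\in\D(2)$ put
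$$V_{\vartheta,\tau}:=\vartheta\ind_{\B_1}-\tau W\in\mathcal B.$$

Take $a_2:=1/2$ and suppose that $a_1,\ldots,a_n$ are chosen, with $n\geq2$. Then the potentials $U_{n,\tau}:=\tau(q_n-W)\ind_{\B_{a_n}}$, $0\leq\tau\leq1$, are already defined. Let $\beta_n:=(1+a_n^d)/2$, so that $a_n^d<\beta_n<1$. By (\ref{e:upper}), for each $\tau$ we have
\begin{equation} \label{e:deficit}
\widetilde N_{U_{n,\tau}}(r)\leq\frac{c_d}{d}\,\beta_nr^d
\end{equation}
for all large $r$. So we can choose $r_n\geq\exp\big(1/(1-\beta_n)\big)$ such that (\ref{e:deficit}) holds at $r=r_n$ for all $\tau\in[0,1]$ outside a set $S_n$ of measure at most $2^{-n}$.

The $U_{n,\tau}$ form a compact subset of $\mathcal B$. By Lemma \ref{l:continuity}, there is $0<\epsilon_n<1/n$ such that $\widetilde N_V(r_n)\leq\widetilde N_{U_{n,\tau}}(r_n)+1$ whenever $V\in\mathcal B$ and $|V-U_{n,\tau}|\leq\epsilon_n$ on the ball of radius $1-\epsilon_n$. We choose $a_{n+1}$ with $\max(a_n,1-\epsilon_n)<a_{n+1}<1$. This completes the construction.

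On $\B_{a_{n+1}}$ we have $V_{\vartheta,\tau}-U_{n,\tau}=\vartheta-\tau q_n$. Since $\beta_n\leq1-1/\log r_n$, it follows that
\begin{equation} \label{e:few}
\widetilde N_{V_{\vartheta,\tau}}(r_n)\leq\frac{c_d}{d}\,r_n^d\Big(1-\frac{1}{\log r_n}\Big)+1
\end{equation}
whenever $\tau\in[0,1]\setminus S_n$ and $|\vartheta-\tau q_n|<\epsilon_n$.

We now apply the two theorems of Dinh and Vu recalled in the Introduction. As $V_{1,0}=\ind_{\B_1}$ belongs to $\Mf_1^{3/4}$, there is a plurisubharmonic function $\Phi\not\equiv-\infty$ on $\D(2)^2$ such that $V_{\vartheta,\tau}\in\Mf_1^{3/16}$ whenever $\Phi(\vartheta,\tau)>-\infty$. A pluripolar set meets $\R^2$ in a set of measure zero. Together with the Borel--Cantelli lemma, this allows us to fix $\tau\in(0,1)$ which belongs to only finitely many $S_n$ and satisfies $\Phi(\cdot,\tau)\not\equiv-\infty$. Put $U:=\tau W$. Then (a) holds.

The set of $\vartheta\in(0,\tau)$ such that $|\vartheta-\tau q_n|<\epsilon_n$ for infinitely many $n$ is a dense $G_\delta$ subset of $(0,\tau)$. For such $\vartheta$, inequality (\ref{e:few}) holds along a sequence of radii tending to infinity. But a potential $V$ in $\Mf_1^\delta$ satisfies $\widetilde N_V(r)=c_dr^d/d+O(r^{d-\delta/2})$. This proves (b) and completes the proof.
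\hfill $\square$

\end{document}
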